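\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\def\mr{\mathbb{R}}
\def\mz{\mathbb{Z}}
\def\mc{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{Slits and Oka structures on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a surgery on complex manifolds which consists in cutting small slits and attaching to one side of each the complement of a convex set. We use it to deform any complex structure on an open manifold of real dimension at least $4$ into one which is Oka and K\"ahler. Together with the integrability theorem of Qian and Tang, this shows that every almost complex structure on such a manifold is homotopic to an Oka one.
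\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The problem of deforming an almost complex structure on an open manifold into an integrable one was studied in the seventies by Gromov \cite{Gr73}, Landweber \cite{La} and Adachi \cite{Ad}, who solved it up to real dimension $6$. In \cite{Co}, Costantino gave a constructive solution for $4$-dimensional handlebodies by means of branched shadows. Recently Samuelsen \cite{Sa} treated dimension $8$, and Qian and Tang \cite{QT} settled the problem in every dimension. These results say little about holomorphic maps into the complex manifolds obtained.

The manifolds which receive the most holomorphic maps are the {\it Oka manifolds}, introduced by Forstneri\v c \cite{Fo06,Fo} after the work of Gromov \cite{Gr89}. Every continuous map from a Stein manifold to an Oka manifold is homotopic to a holomorphic one, with approximation and interpolation. Noncompact examples include complements of polynomially convex compact sets \cite{Ku24} and of many closed convex sets \cite{FW} in $\mc^n$, $n\ge2$. The closest result to ours is due to Guo, Kusakabe and Wang \cite{GKW}: every countable finite-dimensional CW complex has the homotopy type of an Oka open subset of some $\mc^N$.

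In this paper we show that the dimension, the diffeomorphism type and the almost complex class of an open Oka manifold can all be prescribed. Manifolds are connected and without boundary, and {\it open} means noncompact. A {\it deformation} is a path of integrable structures on a fixed manifold, continuous for $C^\infty$ convergence on compact sets.

After a section recalling sprays and their gluing, we give a pointwise criterion for the Oka property which can be tested on holomorphic discs. We then describe the surgery and use the criterion to prove the following:

\begin{teo}\label{teo:psh}
Let $(M,J)$ be a complex manifold of complex dimension $n\ge2$ carrying a smooth strictly plurisubharmonic function, and let $K\subset M$ be compact. There is a deformation of $J$, constant on $K$, to an Oka structure which also carries a strictly plurisubharmonic function.
\end{teo}

For instance, every Stein structure in dimension $n\ge2$ is a limit of Oka structures on the same manifold. In the last subsection we deduce our main result:

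\begin{teo}\label{mainteo}
Let $M$ be an open manifold of real dimension $2n\ge4$.
\begin{enumerate}
\item Every complex structure on $M$ can be deformed to one which is Oka and K\"ahler.
\item Every homotopy class of almost complex structures on $M$ contains a complex structure which is Oka and K\"ahler.
\end{enumerate}
In particular, $M$ admits an Oka structure if and only if it is almost complex.
\end{teo}

No assumption is made on the number or the indices of the handles of $M$. Neither hypothesis can be dropped: the only open Oka curves are $\mc$ and $\mc^*$, and there are closed almost complex $4$-manifolds with no complex structure \cite{VdV}. The theorem of Qian and Tang is used only to pass from (1) to (2); for the interior of a $4$-dimensional handlebody one can use \cite{Co} instead. We do not prove a parametric version: we do not know whether the inclusion of Oka structures into all complex structures on $M$ is a weak homotopy equivalence.

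The criterion of Section \ref{sec:flex} is in the spirit of Kusakabe's localization principle \cite{Ku21} and of the one-variable constructions of Alarc\'on and Forstneri\v c \cite{AF}. This subject is moving quickly (see \cite{GKW,OA}), and we claim no priority for the criterion itself. We prove it in full, in the form which the surgery requires.

\section{Oka manifolds and sprays}
This section contains standard material; a complete account is in \cite[Chapter 5]{Fo}. Here and in the next section $X$ is a complex $n$-manifold with a fixed Riemannian distance. ``Near'' means ``on a neighborhood of''. A {\it box} in $\mc^m$ is a product of $m$ closed rectangles, possibly degenerate, with sides parallel to the axes.

\begin{defi}
$X$ is {\it Oka} if every map to $X$ holomorphic near a compact convex set $K\subset\mc^m$ is a uniform limit on $K$ of holomorphic maps $\mc^m\to X$.
\end{defi}

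By successive approximation, it suffices to approximate by maps defined on arbitrarily large balls.

\begin{defi}
A {\it spray} is a holomorphic map $F(z,w)$ from an open subset of $\mc^m\times\mc^n$ to $X$ whose partial differential $\partial_wF$ is everywhere invertible.
\end{defi}

If $f$ is holomorphic near a compact convex set $K$, there is a spray near $K\times\{0\}$ with $F(\cdot,0)=f$. Indeed, over a convex neighborhood of $K$ the bundle $f^*TX$ is trivial and the graph of $f$ has a Stein neighborhood \cite{Siu}. One extends a frame to vertical vector fields on it and composes their flows.

We use the following form of the gluing lemma of Gromov and Forstneri\v c.

\begin{lemma}[Gluing]\label{lem:glue}
Let $D\subset\mc^m$ be a smoothly bounded strongly convex domain, and write $D=A\cup B$ with $A,B$ open and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $V\subset\mc^k$ and $W'\Subset W\subset\mc^n$ be bounded open sets. Let $F_A^\nu$ and $F_B^\nu$ be sequences of holomorphic maps from $A\times V\times W$ and $B\times V\times W$ to $X$. Suppose that on $(A\cap B)\times V\times W$ both converge uniformly to a spray defined near the closure of this set. Then for large $\nu$ there are holomorphic maps $F^\nu:D\times V\times W'\to X$ such that
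$$F^\nu(z,v,w)=F_A^\nu(z,v,w+a^\nu(z,v,w))\quad\text{for }z\in A,\qquad \sup|a^\nu|\to0.$$
\end{lemma}
\begin{proof}
Fix $W'\Subset W''\Subset W$. By the inverse function theorem, on $(A\cap B)\times V\times W''$ we have $F_A^\nu(z,v,w)=F_B^\nu(z,v,w+c^\nu(z,v,w))$, with $c^\nu$ holomorphic and tending uniformly to $0$.

Let $\chi$ be a smooth function equal to $0$ near $\overline{A\setminus B}$ and to $1$ near $\overline{B\setminus A}$. Let $T$ be a linear solution operator for $\bar\partial$ on closed $(0,1)$-forms on $D$, bounded in the sup norm \cite{HL}. For $u$ bounded and holomorphic on $(A\cap B)\times V\times W'$, put
$$\mathcal Au=T(u\bar\partial\chi)-\chi u,\qquad \mathcal Bu=T(u\bar\partial\chi)+(1-\chi)u.$$
These are holomorphic over $A$ and $B$ respectively, the two operators are bounded, and $\mathcal Bu-\mathcal Au=u$. By the Cauchy estimates, for large $\nu$ the map $u\mapsto c^\nu(z,v,w+\mathcal Au)$ is a contraction of a small ball, and its fixed point $u^\nu$ tends to $0$. The maps $F_A^\nu(z,v,w+\mathcal Au^\nu)$ and $F_B^\nu(z,v,w+\mathcal Bu^\nu)$ agree over $A\cap B$.
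\end{proof}

In particular, over any open subset of $A\times V$ where $F_A^\nu$ converges uniformly, $F^\nu$ converges locally uniformly to the same limit.

\section{Flexible points}\label{sec:flex}
\subsection{Extension in some of the variables}
\begin{defi}
Let $K=K_1\times\dots\times K_m$ be a product of compact subsets of $\mc$ and let $I$ be a set of variables. A holomorphic map $f$ to $X$ is {\it $I$-extendable on $K$} if there are open sets $O_j\supset K_j$ with the following property. For every $R$, the map $f$ is a uniform limit on $\prod O_j$ of holomorphic maps defined on
$$\prod_{j\in I}\bigl(O_j\cup\{|z_j|<R\}\bigr)\times\prod_{j\notin I}O_j.$$
If $I$ consists of all the variables we say that $f$ is {\it extendable on $K$}.
\end{defi}

It is essential that the $O_j$ depend neither on $R$ nor on the accuracy. The property passes to smaller $I$ and smaller $K$.

\begin{rem}\label{rem:runge}
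Let $j\in I$. Suppose that $\varphi$ is holomorphic near a compact set $L\subset\mc$ with connected complement, and that $\varphi(L)\subset K_j$. Substituting $\varphi$ for $z_j$ gives an $I$-extendable map, with $L$ in place of $K_j$, because $\varphi$ is a limit of polynomials near $L$.
\end{rem}

The first lemma says that a new variable need only be tested on one slice.

\begin{lemma}\label{lem:slice}
Let $K\subset\mc^m$ be a box and $F(z,w)$ a spray near $K\times\{0\}$. Let $I\subset\{1,\dots,m\}$, $j\in\{1,\dots,m\}\setminus I$ and $a\in K_I=\prod_{i\in I}K_i$. Suppose that $F$ is $I$-extendable on $K\times\{0\}$ and $z_j$-extendable on $(K\cap\{z_I=a\})\times\{0\}$. Then $F$ is $(I\cup\{j\})$-extendable on $K\times\{0\}$.
\end{lemma}
\begin{proof}
Assume $a=0$ and write $t=z_j$. The variables other than $t,z_I$ will stay in fixed small neighborhoods on which both hypotheses hold. Choose closed rectangles $K_j\subset R_0\subset R_1\subset R_2$, each in the interior of the next, with $R_2$ inside the sets $O_j$ of both hypotheses. Fix a large $R$, put $D=\{|t|<R\}$, and let $\ell$ be a segment joining $R_0$ to the exterior of $\overline D$.

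By Mergelyan's theorem there is a polynomial $g$, as close as we like to the identity on $R_0$, with $g(R_0\cup\ell)\subset\Int R_1$. The compact set
$$\Sigma=\{t\in\overline D:\ g(t)\notin\Int R_1\}$$
misses $R_0\cup\ell$, so $R_0$ lies in the unbounded component of its complement. By Runge's theorem there is a polynomial $\lambda$ as close as we like to $1$ on $R_0$ and to $0$ on $\Sigma$. For $t\in D$ and $|z_i|<R$, $i\in I$, put
$$\Phi(t,z_I)=(g(t),\lambda(t)z_I).$$
Let $A=D\cap g^{-1}(\Int R_2)$ and $B=D\setminus g^{-1}(R_1)$. Over $A$ we compose $\Phi$ with the approximating maps of the first hypothesis. Over $B\subset\Sigma$ the vector $\lambda(t)z_I$ is small, so we can compose $\Phi$ with those of the second. Over $A\cap B$ both sequences converge to the spray $F\circ\Phi$. Lemma \ref{lem:glue} gives maps defined for $|t|,|z_i|<R$ which converge to $F\circ\Phi$ on a fixed neighborhood of $K\times\{0\}$. There $F\circ\Phi$ is as close to $F$ as we like.
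\end{proof}

The second lemma says that extendability over a disc need only be tested on its boundary, and that finitely many boundary points may be ignored.

\begin{lemma}\label{lem:boundary}
Let $\Omega\subset\mc$ be a bounded convex domain, $Z\subset\partial\Omega$ a finite set and $Q\subset\mc^k\times\mc^n$ a box. Let $F(t,v,w)$ be a spray near $(\overline\Omega\setminus Z)\times Q$, which is $t$-extendable on $\gamma\times Q$ for each compact arc $\gamma\subset\partial\Omega\setminus Z$. Then $F$ is $t$-extendable on $L\times Q'$ for each compact $L\subset\Omega$ and each box $Q'\subset\Int Q$.
\end{lemma}
\begin{proof}
We may assume $Z\ne\emptyset$. We first send $Z$ to infinity. Identify $\overline\Omega$ with the closed unit disc by a Riemann map, so that $Z=\{a_1,\dots,a_l\}$, and put
$$\kappa(t)=t\prod_{j=1}^l(1-t/a_j)^{-1/l}.$$
The function $t\kappa'/\kappa=\frac1l\sum_j(1-t/a_j)^{-1}$ has real part greater than $1/2$ in the disc and equal to $1/2$ on the circle minus $Z$. So $\kappa$ is univalent and starlike, its argument increases strictly along each boundary arc, and it tends to infinity at $Z$. Its inverse gives a homeomorphism $\varphi:\overline S\to\overline\Omega\setminus Z$, holomorphic on a star-shaped domain $S\subset\mc$. The complement of $\overline S$ has components $S_1,\dots,S_l$, and each $\varphi(\partial S_j)$ is one component of $\partial\Omega\setminus Z$.

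Let $D$ be a large disc centered at $0$ and $\Sigma=\overline S\cap\overline D$. Each $\varphi(\partial S_j\cap\overline D)$ lies in a compact arc of $\partial\Omega\setminus Z$; let $O_j$ be the neighborhood of this arc given by the hypothesis. By Mergelyan's theorem, choose a polynomial $g$ so close to $\varphi$ on $\Sigma$ that $F$ is defined near $g(\Sigma)\times Q$ and $g(\partial S_j\cap\overline D)\subset O_j$. For small $\eta$ put
$$A=D\cap\{\dist(\cdot,\Sigma)<2\eta\},\qquad B=D\cap\{\dist(\cdot,\Sigma)>\eta\}.$$
Over $A$ use $F(g(\cdot),v,w)$. Over $B\cap S_j$ use the maps approximating $F$ on $O_j\times Q$, composed with $g$. Since $g(A\cap S_j)\subset O_j$, Lemma \ref{lem:glue} applies. It shows that $F(\varphi(\cdot),v,w)$ is extendable in its first variable on $L'\times Q'$ for each compact $L'\subset S$. Now apply Remark \ref{rem:runge} to $\varphi^{-1}$ on the convex hull of $L$.
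\end{proof}

\subsection{Flexible points and holomorphic discs}
\begin{defi}
A point $x\in X$ is {\it flexible} if some biholomorphic germ $(\mc^n,0)\to(X,x)$ is extendable on $\{0\}$. We denote the set of flexible points by $G$.
\end{defi}

The set $G$ is open. Any holomorphic germ $(\mc^m,a)\to(X,x)$ with $x\in G$ is extendable on $\{a\}$: write it in the chart and use its Taylor polynomials.

\begin{prop}\label{prop:box}
If $f$ is holomorphic near a box $K\subset\mc^m$ and $f(K)\subset G$, then $f$ is extendable on $K$.
\end{prop}
\begin{proof}
Choose a spray $F(z,w)$ with $F(\cdot,0)=f$, and a neighborhood $O$ of $K$ over which it is defined and with $f(O)\subset G$. We show that $F$ is $z$-extendable on $K'\times\{0\}$ for each box $K'\subset O$, by induction on the number of factors of $K'$ which are not points. If there are none, this is flexibility.

Otherwise write $K'=K_1\times K''$ with $K_1$ not a point, and take an open rectangle $\Omega\supset K_1$ with $\overline\Omega\times K''\subset O$. By induction $F$ is $z$-extendable on $\{a\}\times K''\times\{0\}$ for all $a\in\overline\Omega$. By compactness there are a subdivision of $\partial\Omega$ into arcs $\gamma$, and a box $Q$ containing $K''\times\{0\}$ in its interior, such that $F$ is $z_1$-extendable on each $\gamma\times Q$. Lemma \ref{lem:boundary} shows that $F$ is $z_1$-extendable on $K'\times\{0\}$. We add the variables $z_2,\dots,z_m$ one at a time by Lemma \ref{lem:slice}. The slices needed have $z_1$ constant, so they are covered by the induction.
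\end{proof}

\begin{prop}[Disc test]\label{prop:disc}
Let $\Omega\subset\mc$ be a bounded convex domain, $Z\subset\partial\Omega$ a finite set, and $Q\subset\mc^n$ a box with $0\in\Int Q$. Let $F(t,w)$ be a spray near $(\overline\Omega\setminus Z)\times Q$. If $F((\partial\Omega\setminus Z)\times Q)\subset G$, then $F(\Omega\times\{0\})\subset G$.
\end{prop}
\begin{proof}
A compact arc $\gamma\subset\partial\Omega\setminus Z$ has a bounded simply connected neighborhood $O$ with $F(O\times Q)\subset G$. Parametrize $O$ conformally by a square. Proposition \ref{prop:box} and Remark \ref{rem:runge} show that $F$ is $t$-extendable on $\gamma\times Q$, so Lemma \ref{lem:boundary} applies.

Let $t_0\in\Omega$. As $G$ is open, there is $t_1\in\Omega$ with $F(t_1,0)\in G$. After a rotation the segment $[t_0,t_1]$ is a box. The spray $F(t,z+w)$, where $z\in\mc^n$, is $t$-extendable on $[t_0,t_1]\times\{(0,0)\}$ and extendable at $(t_1,0,0)$. Applying Lemma \ref{lem:slice} $n$ times, we find that it is $(t,z)$-extendable on the former set. Setting $t=t_0$ and $w=0$ shows that $F(t_0,0)$ is flexible.
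\end{proof}

Taking $Z=\emptyset$, we see that a closed holomorphic disc with boundary in $G$ lies in $G$.

\subsection{Flexible points and the Oka property}
\begin{teo}\label{teo:criterion}
If every point of $X$ is flexible, then $X$ is Oka.
\end{teo}
\begin{proof}
We prove the following by induction on $m$. If $K\subset\mc^m$ is compact and convex and $Q$ is a box of any dimension, every $f$ holomorphic near $K\times Q$ is a limit on $K\times Q$ of maps defined on arbitrarily large balls. For $m=0$ this is Proposition \ref{prop:box}.

{\bf Step 1: reduction to one cut.} Enlarging and translating $K$, assume that it is strictly convex and that $0\in\Int K$. Consider the pairs $(t,p)$ where $t$ is a complex linear form, $p\in K$, and $\max_K\re t=\re t(p)=1$. By strict convexity and compactness there is $\epsilon\in(0,1)$ such that, for all these pairs,
\begin{equation}\label{eq:cap}
z\in(1+\epsilon)K,\quad\re t(z)\ge1\quad\Longrightarrow\quad z-p\in K.
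\end{equation}
It suffices to approximate $f$ by maps holomorphic near $(1+\epsilon)K\times Q$. Indeed, by scaling we can repeat this until the domain contains a box containing $K\times Q$, and then use Proposition \ref{prop:box}.

Finitely many of the half-spaces $\{\re t\le1\}$ cut $(1+\epsilon)K$ down to a set over which $f$ is defined. We undo these cuts one at a time. So let $P$ be compact and convex with $K\subset P\subset(1+\epsilon)K$, and let $P^-=P\cap\{\re t\le1\}$. We must approximate, on $P^-\times Q$, a map $f$ holomorphic near this set by maps holomorphic near $P\times Q$.

{\bf Step 2: crossing the cut.} Put $s=\max(\re t(z)-1,0)$ and
$$r(z)=z-sp=(1-s)z+s(z-p).$$
By \eqref{eq:cap}, $r(P)\subset P^-$. In linear coordinates $(t,z')$ with $z'(p)=0$, the map $r$ has the form $(\rho(t),z')$. Take a spray $F$ through $f$, defined near $O\times Q\times\{0\}$ for a neighborhood $O$ of $P^-$. Choose a smoothly bounded strongly convex domain $D\supset P$ with $r(\overline D)\subset O$.

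Divide the half-plane $\{\re t>1\}$ into half-strips $S_j$ by the rays $1+ij\delta+\mr_+t(p)$, $j\in\mz$. Then $\gamma_j=\rho(\overline S_j)$ is a segment of length $\delta$. Let $V_j\subset\mc^{m-1}$ be the $z'$-projection of $\overline D\cap t^{-1}(\overline S_j)$. It is compact and convex, and $\gamma_j\times V_j\subset O$ if $\delta$ is small. By induction, $F$ can be approximated on a fixed neighborhood of $\gamma_j\times V_j\times Q\times\{0\}$ by maps $F_j^\nu$ defined on arbitrarily large balls.

Let $\Sigma$ be the union of $\{\re t\le1\}$ and the rays, intersected with a large closed disc. By Mergelyan's theorem there is a polynomial $g$ close to $\rho$ on $\Sigma$. For small $\eta$, define $A,B\subset D$ by $\dist(t,\Sigma)<2\eta$ and $\dist(t,\Sigma)>\eta$. Compose $(g(t),z')$ with $F$ over $A$, and with $F_j^\nu$ over $B\cap t^{-1}(S_j)$. On $A\cap t^{-1}(S_j)$ the point $(g(t),z')$ is close to $\gamma_j\times V_j$, so Lemma \ref{lem:glue} applies. As $g(t)$ is close to $t$ on $P^-$, the glued maps at $w=0$ give the required approximation.
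\end{proof}

\section{Slits in complex manifolds}
Until the last subsection, $(M,J)$ is a complex manifold of dimension $n\ge2$ and $h$ is a smooth strictly plurisubharmonic Morse function on it. We fix a complete Riemannian metric and denote its open balls by $B(x,r)$. For $z\in\mc^n$ we write $\pi(z)=(\im z_1,z_2,\dots,z_n)\in\mr^{2n-1}$.

\begin{defi}
A {\it standard chart} is a holomorphic coordinate ball $N$ such that:
\begin{enumerate}
\item $h|_N$ extends to a smooth function on $\mc^n$ with positive definite real Hessian, and $\partial h/\partial\re z_1>0$ on $N$;
\item for each $c\in h(N)$ there is a smooth function $\psi$ on $\mr^{2n-1}$, with Hessian bounded above by a negative constant, such that $h-c$ and $\re z_1-\psi(\pi z)$ have the same sign on $N$.
\end{enumerate}
\end{defi}

Each regular point $x$ of $h$ has a standard chart. Take coordinates in which $h=h(x)+\re z_1+L(z)+O(|z|^3)$, with $L$ a positive Hermitian form. Near $0$ the levels are graphs of functions $\psi$ with negative definite Hessian. Both $h$ and these functions extend from a small ball by cutting off the remainders of their quadratic Taylor polynomials.

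\begin{defi}
A {\it slit} of {\it level} $c$ is a smoothly embedded closed $(2n-1)$-disc $C\subset\{h=c\}$ lying in a standard chart; we put $\mathring C=C\setminus\partial C$. A {\it tail} of $C$ is a smooth properly embedded ray which starts at a point of $\mathring C$, transversally and towards $\{h>c\}$. A {\it system of slits} is a locally finite family of slits with distinct levels, each with a tail. The tails are required to be disjoint and locally finite, and to meet the slits only at their initial points.
\end{defi}

\subsection{The surgery}
Given a system of slits, let $E$ be the union of the slits and tails, and let $U=M\setminus E$. In the chart of a slit $C$ put $\tau=\re z_1-\psi(\pi z)$ and
$$\Lambda_C=\{\pi z\in\pi\mathring C,\ -\eta_C<\tau<0\},\qquad O_C=\{z\in\mc^n:\ \tau>0\}.$$
We take the $\eta_C>0$ so small that the sets $\overline\Lambda_C$ lie in their charts, are disjoint and locally finite, and satisfy $\overline\Lambda_C\cap E=C$. The set $H_C=\Lambda_C\cup\mathring C\cup O_C$ is open in $\mc^n$. We define $X$ by gluing a separate copy of each $H_C$ to $U$ along $\Lambda_C$. Thus a path crossing $\mathring C$ from below leaves $M$ and enters $O_C$.

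The frontier of $\Lambda_C$ in $H_C$ is $\mathring C$, which has been deleted from $U$. Hence $X$ is Hausdorff, and it is a complex manifold. The convex extensions of $h$ in the charts extend $h|_U$ to a strictly plurisubharmonic function on $X$.

\begin{lemma}\label{lem:topology}
There is a deformation of $J$ to a structure biholomorphic to $X$. It can be taken constant outside any given neighborhood of $E$.
\end{lemma}
\begin{proof}
We show that both inclusions $U\subset M$ and $U\subset X$ are isotopic, through open embeddings, to diffeomorphisms, moving only points close to $E$. These isotopies give embeddings $\alpha_s:M\to M$ with $\alpha_0=\mathrm{id}$ and $\alpha_1(M)=U$, and embeddings $\beta_s:U\to X$ from the inclusion to a diffeomorphism. The deformation is $\alpha_s^*J$ followed by $(\beta_s\alpha_1)^*J_X$.

For the first inclusion we stretch along lines. Let $Y$ be a manifold, and let $O\subset Y\times\mr$ be an open set meeting each line $\{y\}\times\mr$ in an interval containing $(-\infty,0]$. Choose a smooth $\mu\ge1$ on $O$, equal to $1$ outside a small neighborhood of the complement of $O$, and at least the reciprocal of the distance to this complement close to it. The maps
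$$(y,u)\mapsto\Bigl(y,\int_0^u\bigl(1-s+s\mu(y,u')\bigr)\,du'\Bigr),\qquad s\in[0,1],$$
join the inclusion to a diffeomorphism onto $Y\times\mr$. A slit has a smooth coordinate ball in which it is a flat round disc and its tail is a radius. Stretching inwards along the other radii, we pass from $U$ to the complement of the tails. Stretching along the lines of disjoint tubular neighborhoods of the tails, we then pass to $M$.

For the second inclusion use the coordinates $(\pi z,\tau)$. After a diffeomorphism of $\mr^{2n-1}$ we may suppose that $\pi C$ is the unit ball. The map
$$(b,u)\mapsto\bigl(b\sqrt{1+u^2},\,u\sqrt{1-|b|^2}\bigr)$$
is a diffeomorphism of $\mathring C\times[0,\infty)$ onto $\mathring C\cup O_C$. So $X$ is obtained by adding an external collar to the manifold with boundary $U\cup\bigcup\mathring C$, whose interior is $U$. Stretching along the collar lines gives the isotopy.
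\end{proof}

\subsection{Flexible points after the surgery}
From here on flexibility refers to $X$.

\begin{lemma}\label{lem:outer}
All the points of $X\setminus U$ are flexible.
\end{lemma}
\begin{proof}
The domain $O_C$ is Oka by \cite{FW}, but a direct argument is short. Let $x\in O_C\cup\mathring C$ and choose $v\neq0$ with $d\tau_x(\mc v)=0$. Concavity of $\psi$ gives a constant $k>0$ with
$$\tau(x+u)\ge\tau(x)+d\tau_x(u)+k|\pi u|^2,$$
and $\pi$ is injective on $\mc v$. If $x\in O_C$, it follows that every complex line $x'+\mc v'$, with $(x',v')$ close to $(x,v)$, lies in $O_C$. Take a basis $v_1,\dots,v_n$ of vectors close to $v$. The spray $x+\sum(z_j+w_j)v_j$ is $z_j$-extendable at $0$ for each $j$, so $x$ is flexible by Lemma \ref{lem:slice}. If $x\in\mathring C$, the disc $x+tv$, $|t|\le1$, lies in $O_C$ except for its center, and Proposition \ref{prop:disc} applies.
\end{proof}

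The next lemma carries flexibility downwards across one level. The boundary of the test disc may cross the rim $\partial C$ of a slit, which does not belong to $X$. This is why exceptional points were allowed in Proposition \ref{prop:disc}.

\begin{lemma}\label{lem:descent}
Each regular point of $h$ has a neighborhood $N'$ and constants $\Theta,\epsilon_0>0$, independent of the system of slits, with the following property. Let $y\in N'\cap U$, $0<c-h(y)<\epsilon_0$ and $d\ge\Theta\sqrt{c-h(y)}$. Suppose that no slit meets $B(y,d)\cap\{h(y)<h<c\}$, and that one of the following holds:
\begin{enumerate}
\item $B(y,d)\cap\{h=c\}\subset\mathring C$ for some slit $C$;
\item for some $c'>c$, all the points of $U\cap B(y,d)\cap\{c<h<c'\}$ are flexible.
\end{enumerate}
Then $y$ is flexible.
\end{lemma}
\begin{proof}
{\bf Step 1: the disc.} Take $N'$ relatively compact in a standard chart. Choose a unit vector $v$ with $dh_y(\mc v)=0$ and put
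$$\phi(t)=y+tv+t^2u,\qquad |t|\le\rho,\quad u\in\mc^n,\ |u|<\rho.$$
For small $\rho$, uniformly in $y\in N'$, the function $h\circ\phi$ has a critical point at $0$ and Hessian bounded below by a positive constant. We can therefore fix $\epsilon_0$ and $\Theta$ so that $\Delta=\{h\circ\phi\le c\}$ lies in $\{|t|<\rho\}$ and $\phi(\Delta)\subset B(y,d)$.

Let $C$ be the slit of level $c$, or the empty set if there is none. On $\Delta\setminus\{0\}$ we have $h(y)<h\circ\phi\le c$, so $\phi(\Delta)$ meets no other slit. For $t\ne0$ the point $\phi(t)$ depends submersively on $u$. By Sard's theorem we may choose $u$ so that $\phi$ is transverse to the tails and to $\partial C$. The tails have codimension $2n-1\ge3$, so $\phi$ misses them. The rim has codimension $2$, so $Z=\phi^{-1}(\partial C)$ is a finite subset of $\partial\Delta$. Put $q(t)=\prod_{a\in Z}(t-a)$. By transversality there is $k>0$ such that, near $\Delta$,
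\begin{equation}\label{eq:rim}
\dist(\phi(t),\partial C)\ge k|q(t)|.
\end{equation}

{\bf Step 2: passing from $M$ to $X$.} In the chart of $C$ take a thin closed prism $\Pi=\{\pi z\in\pi C,\ 0\le\tau\le\eta\}$, and let $\Gamma$ be its side face, which lies over $\pi(\partial C)$. There is a constant $k'$ with
\begin{equation}\label{eq:side}
\dist(z,\partial C)\le k'(h(z)-c)\qquad(z\in\Gamma).
\end{equation}
Let $\mathcal N\subset B(y,d)$ be an open neighborhood of $\phi(\Delta)$ which misses the tails, the other slits and the top face of $\Pi$. Define $\sigma:\mathcal N\setminus\Gamma\to X$ by regarding the points of $\Pi$ as points of $H_C$, and the other points as points of $U$. This map is locally biholomorphic. (If $C$ is empty, so are $\Pi$ and $\Gamma$.)

{\bf Step 3: the spray.} For small $\epsilon>0$ the domain
$$\Omega=\{|t|<\rho:\ h(\phi(t))<c+\epsilon|q(t)|^2\}$$
is convex and close to $\Delta$, and $Z\subset\partial\Omega$. Put
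$$f(t,w)=\phi(t)+q(t)^2w.$$
Let $w$ range in a box $Q$ about $0$ whose size is small compared with $\epsilon$. Then $f(\overline\Omega\times Q)\subset\mathcal N$ and $|h\circ f-h\circ\phi|\le\epsilon|q|^2/2$. Using \eqref{eq:rim}, we have on $\overline\Omega\times Q$
$$h\circ f\le c+2\epsilon|q|^2,\qquad \dist(f,\partial C)\ge k|q|/2.$$
For small $\epsilon$, these inequalities and \eqref{eq:side} show that $f(t,w)\notin\Gamma$ when $t\notin Z$. Hence $F=\sigma\circ f$ is a spray near $(\overline\Omega\setminus Z)\times Q$.

On $(\partial\Omega\setminus Z)\times Q$ we have $c<h\circ f\le c+2\epsilon|q|^2$. In case (1), $\phi(\partial\Delta)\subset\mathring C$, so for small $\epsilon$ all these boundary values of $F$ lie in $O_C$. In case (2) they lie either in $O_C$ or in $U\cap B(y,d)\cap\{c<h<c'\}$. In both cases they are flexible. By Proposition \ref{prop:disc}, so is $F(0,0)=y$.
\end{proof}

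\section{Slits and Oka structures}
\subsection{A sufficiently dense system of slits}
Let $K\subset M$ be compact. As $M$ carries a strictly plurisubharmonic function, it is open. We enlarge $K$ so that its complement has no relatively compact component. The critical set of $h$ is closed and discrete. Hence its union with $K$ has a neighborhood $V=\bigcup V_\lambda$, where the $V_\lambda$ form a locally finite family of relatively compact open sets with disjoint closures.

\begin{prop}\label{prop:system}
There is a system of slits with $E\cap K=\emptyset$ such that every point of $U\setminus V$ is flexible.
\end{prop}
\begin{proof}
{\bf Step 1: the slits.} Let $r:M\to(0,1)$ be a function with Lipschitz constant at most $1/100$. Such a function can be chosen smaller than any given positive continuous function. Each smallness condition on $r$ below is locally uniform on $M\setminus V$ and independent of the slits, so we may impose all of them at the outset.

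Choose a maximal family of points $x_i\in M\setminus V$ for which the balls $B(x_i,r_i/4)$ are disjoint, where $r_i=r(x_i)$. The balls $B(x_i,r_i)$ cover $M\setminus V$, and the closed balls $B_i=\overline B(x_i,3r_i)$ form a locally finite family. If $B_j$ meets $B_i$, then $r_i/2\le r_j\le2r_i$. For small $r$ the metric on $B(x_i,20r_i)$ is nearly Euclidean. Comparing volumes, we see that at most $\nu$ balls $B_j$ meet a given $B_i$, where $\nu$ depends only on $n$.

Choose numbers $\theta_i$ so that the progressions $S_i=\theta_i+r_i^3\mz$ are pairwise disjoint. The slits are the sets
$$B_i\cap\{h=c\},\qquad c\in S_i\cap h(B(x_i,2r_i)).$$
For small $r$ they miss $K$ and lie in standard charts. They are smooth discs, since after rescaling by $1/r_i$ they are close to sections of a ball of radius $3$ by hyperplanes at distance at most $2$ from its center.

{\bf Step 2: the tails.} Exhaust $M$ by compact sets $K=K_0\subset K_1\subset\cdots$ whose complements have no relatively compact components. From an interior point of each slit draw a proper ray, starting upwards and avoiding the largest $K_j$ which the slit misses. These rays form a locally finite family. By general position they can be made embedded and disjoint. A small subdisc of each slit, around the initial point, now meets the rays only at that point. Move the rays by diffeomorphisms, supported near the slits, which expand these subdiscs to the whole slits and preserve their two sides. This gives the tails.

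{\bf Step 3: flexibility.} Let $x\in U\cap B(x_i,r_i)$, and let $c^*$ be the least element of $S_i$ greater than $h(x)$. Then $c^*-h(x)\le r_i^3$. For small $r$ we have $c^*\in h(B(x,r_i))$, so $C^*=B_i\cap\{h=c^*\}$ is a slit. Put $c_0=h(x)$, and let $c_1<\dots<c_l=c^*$ be the levels in $(c_0,c^*]$ of the slits which meet $B(x,r_i)$. At most $\nu$ progressions contribute, each at most $9$ times, so $l\le9\nu$.

Put $d=r_i/(9\nu)$. For small $r$, the ball $B_i$ lies in a neighborhood $N'$ as in Lemma \ref{lem:descent}, with $r_i^3<\epsilon_0$ and $\Theta r_i^{3/2}\le d$. We prove the following by descending induction on $k=l-1,\dots,0$:
$$y\in U,\quad \dist(y,x)\le kd,\quad c_k\le h(y)<c^*\quad\Longrightarrow\quad y\text{ is flexible}.$$
If $h(y)\ge c_{k+1}$, this is part of the statement for $k+1$. Otherwise we apply Lemma \ref{lem:descent} with $c=c_{k+1}$. Since $B(y,d)\subset B(x,r_i)$, no slit of intermediate level meets $B(y,d)$. For $k=l-1$, condition (1) holds with the slit $C^*$. For $k<l-1$, condition (2) holds with $c'=c^*$, by the statement for $k+1$. The case $k=0$ says that $x$ is flexible.
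\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:psh}]
Perturb the given function to a strictly plurisubharmonic Morse function $h$, and perform the surgery on the system of Proposition \ref{prop:system}. By Lemma \ref{lem:topology} and Theorem \ref{teo:criterion}, it remains to show that every point of $X$ is flexible. By Lemma \ref{lem:outer} and Proposition \ref{prop:system}, any nonflexible point lies in $U\cap V$.

Suppose that some $U\cap V_\lambda$ contains nonflexible points, and let $c$ be the supremum of $h$ over them. Choose such points $y_j$ converging to a point $y\in M$ with $h(y)=c$. All the points of $U\cap\{h>c\}$ close to $y$ are flexible.

Assume first that $y$ is a regular point. Only finitely many slits come close to it. For large $j$ we can thus apply Lemma \ref{lem:descent}(2) to $y_j$, with the level $c$ if $h(y_j)<c$, and with a slightly larger level if $h(y_j)=c$. So $y_j$ is flexible, a contradiction.

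Assume now that $y$ is a critical point; then no slit comes close to it. In coordinates centered at $y$ we have $h=c+\re P(z)+L(z)+O(|z|^3)$, with $P$ a complex quadratic form and $L$ a positive Hermitian form. As $n\ge2$, the form $P$ vanishes on a complex line. A small disc about $y$ in this line has its boundary in $\{h>c\}$. Translate it so that its center is $y_j$, and perturb it, fixing the center, so that it misses the tails. It then lies in $U$ and has flexible boundary. Proposition \ref{prop:disc} again gives a contradiction.
\end{proof}

\subsection{Oka representatives of almost complex structures}
We need three known results about an open manifold $M$; for the first two see also \cite{EM}.
\begin{enumerate}
\item[(a)] (Gromov \cite{Gr69}.) Let $Y$ be a manifold and let $\mathcal R$ be an open subset of the jet space $J^2(M,Y)$, invariant under local diffeomorphisms of $M$. Every section of $\mathcal R$ is homotopic, through sections of $\mathcal R$, to the $2$-jet of a smooth map.
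\item[(b)] (Phillips \cite{Ph}.) Two local diffeomorphisms from $M$ whose differentials are homotopic through fiberwise isomorphisms are smoothly homotopic through local diffeomorphisms.
\item[(c)] (Qian and Tang \cite[Theorem A]{QT}.) Every almost complex structure on $M$ is homotopic to an integrable one.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{mainteo}]
Let $J$ be a complex structure on $M$. Let $\mathcal R$ consist of the $2$-jets of maps $(f,h):M\to M\times\mr$ such that $df$ is invertible and $h\circ f^{-1}$ has positive definite Levi form with respect to $J$. This set is open and invariant. It has a section: take the jet of the identity for $f$, and for $h$ the jet with zero value, zero differential and Hessian equal to a Hermitian metric.

By (a) we obtain a pair $(f,h)$ such that $h$ is strictly plurisubharmonic for $f^*J$, and $df$ is homotopic to the identity through fiberwise isomorphisms. By (b) there is a homotopy of local diffeomorphisms $f_s$ from the identity to $f$. Thus $f_s^*J$ deforms $J$ to a structure satisfying the hypothesis of Theorem \ref{teo:psh}. That theorem deforms it further to an Oka structure with a strictly plurisubharmonic function $h'$, and $i\partial\bar\partial h'$ is a K\"ahler form. This proves (1). Statement (2) follows from (1) and (c).
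\end{proof}

\end{document}
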